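\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\ub}{\mathbf{u}}
\newcommand{\ol}{\overline}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}
\title[Eigenforms and unlikely intersections]{Eigenforms, unlikely intersections, and Siegel-Veech constants}
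\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one-parameter algebraic families of translation surfaces defined over $\ol\Q$. We assume that the Jacobian has a degenerating simple factor on which the $1$-form is non-zero, and that this factor has dimension at least three or is a surface with endomorphism ring $\Z$. We show that all but finitely many members of such a family have the same $\GL^+(2,\R)$-orbit closure, hence the same Siegel-Veech constants. The main step is a finiteness theorem for the parameters at which an Abelian integral reduces to an elliptic integral or, in dimension two, comes from an eigenform for real multiplication.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statements of the results}
Let $\Omega\Mc_g(\kappa)$ be a stratum of Abelian differentials, and let $V\subset\Pb\Omega\Mc_g(\kappa)$ be an irreducible algebraic curve defined over $\ol\Q$. By \cite{EM18,EMM15,Fi16a}, the $\GL^+(2,\R)$-orbit closures form a countable collection of algebraic subvarieties, and there is a smallest one, $\Mc_V$, whose projectivization contains $V$. So all but countably many points of $V$ have a dense orbit in $\Mc_V$. We ask whether the exceptions are finite in number.

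The difficulty is that proper orbit closures are often dense in $\Mc_V$. Torus covers are dense in every stratum. The Prym eigenform loci $\Omega E_D(2,2)^{\rm odd}$ are dense in the Prym locus $\tilde{\mathcal Q}(4,-1^4)$. Nguyen \cite{Ng26} has shown that, for non-square $D>9$, these loci have the same constants $25/9,\,3,\,2/9$ for saddle connections joining the two zeros as the Prym locus itself. In general, Siegel-Veech constants vary with the orbit closure.

We say that an Abelian scheme $A$ over a curve is \emph{admissible} if
\begin{itemize}
\item its geometric generic fiber is simple;
\item it degenerates, that is, it fails to have potentially good reduction at some point of the completed curve;
\item either $\dim A\geq3$, or $\dim A=2$ and the geometric generic fiber has endomorphism ring $\Z$.
\end{itemize}
Here $\dim A$ is the relative dimension. Our main result is the following.

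\begin{Theorem}\label{th:main}
Assume that, over a finite cover of $V$, the family of Jacobians has an admissible Abelian subscheme on which the $1$-form does not vanish identically. Then all but finitely many points of $V$ have a dense $\GL^+(2,\R)$-orbit in $\Mc_V$.
\end{Theorem}

The hypothesis holds, for instance, if $g\geq3$, the generic Jacobian is simple, and the moduli of flat cylinders are unbounded on $V$.

\begin{Corollary}\label{cor:SV}
Under the same hypothesis, all but finitely many surfaces in $V$ have the Siegel-Veech constants of $\Mc_V$. Unless $V$ lies in a Teichm\"uller curve, it contains only finitely many Veech surfaces.
\end{Corollary}

The constants of an individual surface are meant in the averaged sense of \cite[Th.~2.12]{EMM15}. As an example, let $F\in\ol\Q[x]$ be separable of degree $2g\geq4$. Then for all but finitely many $t\in\C$, the surface
\begin{equation}\label{eq:example}
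\big(\,y^2=(x-t)F(x),\ dx/y\,\big)
\end{equation}
has a dense orbit in the hyperelliptic component of $\Omega\Mc_g(2g-2)$.

Theorem~\ref{th:main} comes from a statement on Abelian integrals. Let $A\to V$ be an Abelian scheme and $\omega$ an invariant relative $1$-form. We call $x\in V(\C)$ \emph{special} if $\omega_x\neq0$ and one of the following holds:
\begin{itemize}
\item[(E)] $\omega_x$ is the pullback of a $1$-form by a homomorphism from $A_x$ to an elliptic curve $E$;
\item[(R)] $\dim A=2$ and $\omega_x$ is an eigenform for a real quadratic subfield of $\End(A_x)\otimes\Q$.
\end{itemize}

\begin{Theorem}\label{th:special}
If $(A\to V,\omega)$ is defined over $\ol\Q$ and $A$ is admissible, then there are only finitely many special points.
\end{Theorem}

In particular, a curve over $\ol\Q$ in $\Pb\tilde{\mathcal Q}(4,-1^4)$ whose Prym variety is admissible meets the union of all the loci $\Pb\Omega E_D(2,2)^{\rm odd}$ in a finite set.

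Eskin, Filip and Wright \cite{EFW18} determined which orbit closures can occur in infinite families, and Baldi and Urbanik \cite{BU24} interpreted their theorem as the geometric part of a Zilber-Pink conjecture. Theorem~\ref{th:main} is a case of the arithmetic part, which concerns isolated intersection points. Its model is the theorem of Masser and Zannier \cite{MZ12} on simultaneous torsion, which can be read as a finiteness theorem for Veech surfaces in a family of tori with three marked points. Theorem~\ref{th:special} is an analogue, for reduction to elliptic integrals, of their work on integration in elementary terms \cite{MZ20}. Related questions appear in \cite[\S8]{PT22} and \cite{KL22}.

Theorem~\ref{th:special} does not follow from the Zilber-Pink conjecture for moduli spaces of Abelian varieties, for which we refer to \cite{DO21,DO25,OAI26}. Indeed, real multiplication is a codimension one condition on Abelian surfaces, and so is the presence of an elliptic factor in unitary families of signature $(n-1,1)$. There it is the condition on $\omega$ that makes the intersection unlikely.

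We do not treat all curves. The method gives nothing when no factor carrying $\omega$ degenerates, and it leaves open the case where the degenerating factors are elliptic curves or surfaces with real multiplication. Some restriction is necessary. If $f_1,f_2:X_t\to E_t$ are independent maps, then $(f_1^*+tf_2^*)\,\omega_{E_t}$ defines a torus cover for every $t\in\Q$, but not for general $t$.

\subsection{Ideas of the proof}
We follow the strategy of Pila and Zannier \cite{PZ08}. The main task is to bound the height of a special point $x$, which we do by estimating its distance to one degenerate point $b$ at every place.

Endomorphisms preserve toric parts. On a cover with level structure, this lets us choose $b$ so that $x$ is integral with respect to $b$ outside a fixed finite set of places. Integrality at cusps plays a similar role in \cite{BP11}.

If there are enough vanishing cycles or enough maps $A_x\to E$, the remaining places give relations between values of $G$-functions, as in Andr\'e's work \cite[Ch.~X]{An89}. This fails in the most common situation, a single vanishing cycle and a single elliptic factor or real multiplication. There we use the fact that the eigenform condition is \emph{linear} in the periods of $\omega$. A special point very close to $b$ then gives a very small linear form in periods attached to $b$. At Archimedean places, this is excluded by the theory of linear forms in logarithms. At finite places we need a transcendence measure for $p$-adic periods, which we prove in Appendix~\ref{sec:app}.

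In dimension two, and only there, we use the recent theorem of \cite{OAI26}.

\section{Degenerating Abelian schemes}\label{sec:prelim}
\subsection{Setting}\label{subsec:setting}
Until the end of \S\ref{sec:count}, $(A\to V,\omega)$ is as in Theorem~\ref{th:special}, and $n=\dim A$. We assume for a contradiction that there is an infinite set $\Sigma$ of special points. These points are algebraic, since their fibers have extra endomorphisms. The constants implied by $\ll$, and those denoted by $C$, do not depend on $x\in\Sigma$.

We are free to remove finitely many points of $V$, to pass to a finite cover, and to change $A$ by an isogeny. We may therefore assume the following.
\begin{itemize}
\item The curve $V$ is smooth, with smooth completion $\ol V$. The data $V,A,\omega$, the points of $\ol V\setminus V$ and the geometric generic endomorphisms are defined over a number field $K\subset\C$.
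\item The scheme $A$ is principally polarized and has a full level $3$ structure. Then all endomorphisms of $A_x$ are defined over $K(x)$ \cite{Si92}.
\item The scheme $A$ extends to a semi-Abelian scheme $\Gc$ over a normal proper model of $\ol V$ over $\Oc_K$ (Gabber's lemma \cite{De85}).
\item The monodromy group $\Gamma$, acting on $H=H_1(A_{x_0},\Z)$, has connected Zariski closure $G$. This group is semisimple \cite{De71}.
\end{itemize}
Fix $b\in\ol V$ such that the maximal torus $\Tb_b$ of $\Gc_b$ has dimension $r\geq1$. Enlarging $K$, we assume that it is split. Let $N$ be the logarithm of the monodromy around $b$. Then $N^2=0$, and $W:=NH_\Q$ is the space $X_*(\Tb_b)\otimes\Q$ of vanishing cycles. Put $R=\End(A)$ and $e=\rk R$. Since $W$ is a module over the division algebra $R_\Q$, we have $e\mid r$.

\subsection{Monodromy}
\begin{Lemma}\label{lm:mono}\leavevmode
\begin{itemize}
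\item[(i)] The representation $H_\Q$ of $G$ is irreducible, with commutant $R_\Q$. The element $N$ has a non-zero component in every simple factor of $\Lie G_\C$.
\item[(ii)] If $\psi\in\End(H_\Q)$ preserves $\gamma W$ for all $\gamma\in\Gamma$, then $\psi\in R_\Q$.
\item[(iii)] If $r=1$ or $n=2$, then $G=\Sp(H_\Q)$.
\end{itemize}
\end{Lemma}
\begin{proof}
(i) This is a standard rigidity argument. Let $G'$ be the smallest normal algebraic subgroup of $G$ with $N\in\Lie G'$. The isotypic components of a polarized variation of Hodge structure are sub-variations \cite{De87}. As $A$ is simple, $G'$ has no non-zero fixed vector. Hence $G'W$ spans $H_\Q$.

The commutant $\mathcal C$ of $G'$ is likewise a sub-variation of $\End(H_\Q)$. Since $N$ acts trivially on it, its limit Hodge structure at $b$ is pure \cite{Sc73}. The restriction $\mathcal C\to\End(W)$ is an injective morphism of limit Hodge structures, and $W$ has a single Hodge type. So $\mathcal C$ is of type $(0,0)$, that is, $\mathcal C=R_\Q$. This gives irreducibility. A simple factor of $\Lie G_\C$ outside $\Lie G'_\C$ would lie in $R\otimes\C$, which commutes with $G$. Hence $G=G'$.

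(ii) These $\psi$ form an algebra $\mathcal B$ normalized by $G$. The image of $H_\Q$ under the radical of $\mathcal B$ is a proper invariant subspace, so $\mathcal B$ is semisimple. The connected group $G$ therefore preserves the two-sided ideal $I=\{\psi\in\mathcal B:\psi H\subset W\}$. Then $IH_\Q\subset W$ is invariant, so $I=0$. For $\psi\in\mathcal B$ we have $[N,\psi]\in I$. Thus $\mathcal B$ commutes with $N$ and its conjugates, hence with $G$.

(iii) In both cases $e=1$, so $H_\C$ is irreducible. If $r=1$, apply the lemma of Kazhdan and Margulis \cite[Lem.~5.11]{De74}. If $n=2$, the only other possibility is the third symmetric power of $\mathrm{SL}_2$, for which $N^2\neq0$.
\end{proof}

Let $Z\subset\Pb(H^*_\C)$ be the Zariski closure of a local branch of the period map $x\mapsto[\omega_x]$. It is irreducible and $G$-invariant.

\begin{Lemma}\label{lm:Z}\leavevmode
\begin{itemize}
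\item[(i)] If $n=2$, then $Z=\Pb^3$.
\item[(ii)] Let $(n,e)=(3,2)$. Then $R_\Q$ is imaginary quadratic. If $\omega$ is an eigenform for $R$, then $Z$ is a plane not defined over $\R$. Otherwise $Z$ is a smooth quadric in $\Pb^5$ or the whole of $\Pb^5$.
\item[(iii)] In all other cases, $\dim Z\geq3$.
\end{itemize}
\end{Lemma}
\begin{proof}
Part (i) follows from Lemma~\ref{lm:mono}(iii).

In (ii), $R_\Q$ is imaginary because $n$ is odd. We have $H^*_\C=U\oplus U^*$, where the two summands are irreducible, non-isomorphic and complex conjugate. So $G_\C=\mathrm{SL}(U)$. Write $\omega=\alpha+\beta$ accordingly. If one term is zero, then $Z=\Pb U$ or $\Pb U^*$. Otherwise, since $\langle\alpha,\beta\rangle=0$, the orbit of $\omega$ is dense in the quadric with this equation.

For (iii), note that since $N^2=0$, exactly one simple factor of $G_\C$ acts non-trivially on each irreducible constituent. So $H^*_\C=\bigoplus H_i$, with one summand for each simple factor. These summands are defined over $\R$, because $G_\R$ is an inner form of a compact group. At a special point, $\langle\omega_x,\ol\omega_x\rangle$ is a rational plane, so its $G$-orbit spans $H^*_\C$. Hence every component of $\omega_x$ is non-zero. The orbit of each component has dimension at least $2$, so $\dim Z\geq3$ if there are several factors.

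Suppose that there is one factor and $\dim Z\leq2$. Then $\Lie G_\C$ has a proper subalgebra of codimension at most $2$, so it is $\mathfrak{sl}_2$ or $\mathfrak{sl}_3$. As $N^2=0$, each constituent is the standard representation or its dual, and $N$ has rank one on it. The multiplicities $m_i$ satisfy $\sum m_i^2=e\leq r=\sum m_i$, so they all equal $1$. This leaves only $n=1$ and $(n,e)=(3,2)$.
\end{proof}

Both lemmas hold for every embedding of $K$ in $\C$, since their hypotheses are algebraic.

\subsection{Complexity of a special point}\label{subsec:complexity}
Let $h\geq1$ be a Weil height on $\ol V$, and put $d(x)=[K(x):K]$. Give $\End(A_x)$ the Rosati norm $\|\psi\|^2=\mathrm{tr}(\psi\psi^\dagger\mid H_1)$. Let $\Delta_0(x)$ be the discriminant of this lattice, and $\Delta(x)=\max(3,\Delta_0(x))$. The endomorphism estimates of Masser and W\"ustholz \cite{MW94} bound $\Delta_0(x)$ polynomially in $d(x)$ and the Faltings height of $A_x$. The latter is $O(h(x))$, so
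\begin{equation}\label{eq:MW}
\Delta(x)\ll\big(d(x)h(x)\big)^C.
\end{equation}
By Minkowski's theorem, $\End(A_x)$ has a basis of elements of norm $\ll\Delta(x)$.

Suppose that $n=2$. By Lemma~\ref{lm:mono}(iii), the image of $V$ in $\mathcal A_2$ is a Hodge generic curve. By \cite{OAI26}, a Hodge generic curve in $\mathcal A_2$ over $\ol\Q$ meets the special subvarieties of dimension at most one in finitely many points altogether. We may thus assume that $\rk\End(A_x)=2$ for all $x\in\Sigma$.

In case (E), let $k$ be the multiplicity of $E$ as an isogeny factor of $A_x$, and let $m=\rk\Hom(A_x,E)$. In case (R), put $k=m=1$. Passing to an infinite subset, we assume that $k$ and $m$ are constant on $\Sigma$. We have $k\leq m$ and $e\mid m$, and $k=1$ if $n=2$.

\begin{Lemma}\label{lm:T}
For $x\in\Sigma$ there is a self-adjoint $T\in\End(A_x)$ with $\|T\|\ll\Delta(x)$ and $T^*\omega_x=\mu\omega_x$, such that the $\mu$-eigenspace of $T^*$ in $\Omega^1(A_x)$ has dimension $k$. The algebraic integer $\mu$ has degree at most two, and $\mu\in\Z$ if $n\geq3$.
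\end{Lemma}
\begin{proof}
In case (R), take a non-scalar element of a short basis. In case (E), let $\varepsilon$ be the central idempotent of the isotypic factor $E^k$. The trace of $\varepsilon\psi$ is an integer for all $\psi\in\End(A_x)$, so $\varepsilon$ lies in the dual lattice. Take $T=\Delta_0(x)\varepsilon$.
\end{proof}

\subsection{Discs around the degenerate point}\label{subsec:discs}
Let $t\in K(V)$ be a local parameter at $b$. We rescale $\omega$ so that it is regular at $b$. For an Archimedean place $v$, let $U_v$ be a small disc around $b$.

Let $v$ be a finite place, and $F$ a sufficiently large finite unramified extension of $K_v$, with uniformizer $\varpi$. There is an integer $c_v\geq0$, zero for almost all $v$, with the following property. Expansion in $s=\varpi^{-c_v}t$ defines a morphism from $\mathrm{Spec}\,\Oc_F[[s]]$ to our model, and the pullback of $\Gc$ is Abelian away from $\varpi s=0$. Let $U_v\subset\ol V(\ol K_v)$ be the corresponding disc $|s|_v<1$. For almost all $v$ it is the residue disc of $b$.

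The maximal torus of the closed fiber lifts uniquely to a split formal subtorus $\Tb_v$ of the completion of $\Gc$ over $\Oc_F[[s]]$. Let $X_v$ be its cocharacter group. We use the following facts from \cite[Exp.~IX]{SGA7} and \cite[Ch.~II, III]{FC90}.
\begin{itemize}
\item[(F1)] The group $X_v$ contains $X_*(\Tb_b)$, with equality for almost all $v$. At $x\in U_v\setminus\{b\}$, the torus $\Tb_v$ specializes to the toric part of $A_x$. So $\End(A_x)$ acts on $X_v$, and preserves the subgroup $\Tb_v[\ell]\subset A_x[\ell]$ for every prime $\ell$. This subgroup is isotropic for the Weil pairing.
\item[(F2)] The monodromy pairing of $A_x$ is $Q_0+v(s(x))Q_1$, for fixed symmetric forms $Q_0,Q_1$ on the dual of $X_v$. It is positive definite and compatible with the Rosati involution.
\item[(F3)] For $\delta\in X_v$, the pullback $\delta^*\omega$ equals $\rho_\delta\,dz/z$, with $\rho_\delta\in\Oc_F[[s]]\otimes F$. Pullback gives a surjection $\Omega^1(A_x)\to\Hom(X_v,\ol K_v)$.
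\end{itemize}
We extend $\delta\mapsto\rho_\delta$ linearly.

\begin{Lemma}\label{lm:nonzero}
Let $\mu$ be as in Lemma~\ref{lm:T}. If $0\neq\delta\in H\otimes\Q(\mu)$, then $\int_\delta\omega$ is not identically zero. If $0\neq\delta\in X_v\otimes\Q(\mu)$, then $\rho_\delta\neq0$.
\end{Lemma}
\begin{proof}
In both cases $\delta$ defines a horizontal linear form on $H^1_{\rm dR}(A/V)$. In the second case, it is the pullback to the constant family $\Gm$, modulo each power of $s$. This construction is $R$-equivariant, and it remains injective after extension of scalars, by (F3) in the second case.

By Lemma~\ref{lm:mono}(i), the sub-connection generated by $\omega$ is the image of a non-zero idempotent $\varepsilon\in R\otimes\ol\Q$. If $\delta$ kills $\omega$ identically, then $\varepsilon\delta=0$. This is impossible if $e=1$. If $e>1$, then $\delta$ is rational, so $a\mapsto a\delta$ is injective on $R_\Q$ and hence on $R\otimes\ol\Q$.
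\end{proof}

For $j\geq1$, let $\Gc^{(j)}$ be the Weil restriction to $K$ of $\Gc\bmod t^j$. This is a connected commutative algebraic group with Lie algebra $\Lie\Gc\bmod t^j$. The first $j$ Taylor coefficients of $\omega$ define $K$-linear forms on $\Lie\Gc^{(j)}$.

\section{Integrality of special points}\label{sec:integral}
A \emph{conjugate of $x$ at $v$} is the image of $x$ under a $K$-embedding $K(x)\to\ol K_v$.

\begin{Proposition}\label{prop:integral}
After replacing $V$ by a finite cover, and $\Sigma$ by an infinite set of lifts of its points, we can choose $b$ so that the following holds for every finite place $v$. If a conjugate of some $x\in\Sigma$ lies in $U_v$, then $\rk X_v>r$. If $r=1$ and $k\geq2$, then no such conjugate lies in $U_v$.
\end{Proposition}
\begin{proof}
Put $W_\Z=W\cap H$. By Lemma~\ref{lm:mono}(ii), there is a finite set $\Gamma_1\subset\Gamma$ such that the map
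\begin{equation}\label{eq:inj1}
\End(H)/R\longrightarrow\bigoplus_{\gamma\in\Gamma_1}\Hom(\gamma W_\Z,H/\gamma W_\Z)
\end{equation}
is injective. If $r=1$, write $W_\Z=\Z w$. For a skew-adjoint $J\in\End(H)$, the form $\langle J\cdot,\cdot\rangle$ is symmetric. So by Lemma~\ref{lm:mono}(iii) we can also arrange that
\begin{equation}\label{eq:inj2}
J\longmapsto\big(\langle J\gamma w,\gamma w\rangle\big)_{\gamma\in\Gamma_1}
\end{equation}
is injective on skew-adjoint elements. Both are maps of free $\Z$-modules of finite rank. Choose a prime $\ell$ modulo which they remain injective.

Pass to the connected cover that trivializes $A[\ell]$, and enlarge $K$. Each $A_x[\ell]$ is now identified with $H/\ell H$. For $\gamma\in\Gamma_1$ there is a point $b_\gamma$ over $b$ at which the $\ell$-torsion of the torus is $\gamma W_\Z\bmod\ell$. On the disc $U_v$ around $b_\gamma$, the corresponding torsion sections lie in $\Tb_v[\ell]$, because they do so at the center and $\Gc[\ell]$ is \'etale and separated in characteristic zero. They fill $\Tb_v[\ell]$ if $\rk X_v=r$.

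Let $x$ be special. The ring $\End(A_x)$ is saturated in $\End(H)$ and strictly contains $R$. So it contains an element $\psi$ whose class in $\End(H)/R$ is primitive. By \eqref{eq:inj1}, $\psi$ does not preserve $\gamma W_\Z\bmod\ell$ for some $\gamma\in\Gamma_1$. By (F1), the first assertion holds for $x$ and $b_\gamma$.

If $r=1$ and $k\geq2$, we choose $\gamma$ differently. For $f_1,f_2:A_x\to E$ with $(f_1,f_2)$ surjective, the endomorphism $f_1^\vee f_2-f_2^\vee f_1$ is skew-adjoint and non-zero. Let $J$ be a primitive rational multiple of it. By \eqref{eq:inj2}, we have $\langle J\gamma w,\gamma w\rangle\not\equiv0\bmod\ell$ for some $\gamma\in\Gamma_1$. Then $\gamma w$ lies in no $J$-stable isotropic subgroup of $H/\ell H$, and (F1) gives the second assertion.

Finally, the same $\gamma$ occurs for infinitely many $x$.
\end{proof}

From now on $b$ is chosen in this way. We fix a finite set $S$ of places that contains the Archimedean ones and those with $c_v>0$ or $\rk X_v>r$.

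\section{Heights of special points}\label{sec:height}
This section is devoted to the following bound.
\begin{Proposition}\label{prop:height}
For $x\in\Sigma$, we have $h(x)\ll\big(d(x)\log\Delta(x)\big)^C$.
\end{Proposition}
The proof depends on the size of the integer $rm/e$.

\subsection{Case $rm/e\geq3$}
We use Bombieri's theorem \cite{Bo81}, in the form given in \cite[VII.5.2]{An89}.

\begin{Theorem}[Bombieri, Andr\'e]\label{th:BA}
Let $y=(y_1,\dots,y_q)$ be $G$-functions over $K$ that solve a linear differential system over $K(z)$. Let $\xi\neq0$ be an algebraic non-singular point of the system. Let $Q$ be a homogeneous polynomial of degree $\nu\geq1$ over a number field containing $K(\xi)$. Assume that $Q(y(\xi))=0$ at every place $w$ for which $|\xi|_w$ is smaller than $1$ and than the radii of convergence of the $y_i$. Assume also that $Q$ is not the specialization at $\xi$ of a homogeneous relation between the $y_i$ over $\ol\Q[z]$. Then the height of $\xi$ is $\ll\nu^C$, with constants depending only on $y$.
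\end{Theorem}

The following choice of coordinate and of radii is borrowed from \cite{DO21,DO25}. Take a function on $\ol V$ whose only zero is $b$, and extract a suitable root. On a finite cover we get a function $z$ whose zeros are simple and lie over $b$. We enlarge $K$ and $S$ accordingly. By Proposition~\ref{prop:integral}, $\xi=z(x)$ satisfies $|\xi|_w\geq1$ at all places $w$ not above $S$.

Let $\gamma_1,\dots,\gamma_{r/e}\in X_*(\Tb_b)$ be a basis of $W$ over $R_\Q$. Let $\omega_1,\dots,\omega_n$ be invariant forms that are regular at $b$ and generically independent. At each zero of $z$, pulling back $\omega_j$ by the formal lift of $\gamma_i$ gives a series $y_{ij}\in K[[z]]$. At an Archimedean place, this series is $\frac1{2\pi\imath}\int_{\gamma_i}\omega_j$. By (F3) and the Picard-Fuchs equations, the $y_{ij}$ are $G$-functions.

Let $y$ consist of these series for all the zeros of $z$, of enough derivatives to form a system, and of $(1-Mz)^{-1}$ and $(1-z/M)^{-1}$. By the choice of the integer $M$, we can make the common radius of convergence at the places of $S$ as small as we wish.

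Let $w$ be a place of $K(x)$ at which a relation is required. Then $w$ lies above $S$, and $x$ is $w$-adically close to one zero of $z$. Realize $E$, up to isogeny, as a subvariety of $A_x$, and let $f_1,\dots,f_m$ be a basis of $\Hom(A_x,E)$. All of these are defined over $K(x)$. The $rm/e\geq3$ elements $f_a\gamma_i$ lie in $H_1(E,\Z)$ if $w$ is Archimedean, and in the cocharacter group of the toric part of $E$ if $w$ is finite. In both cases they satisfy a non-trivial relation $\sum c_{ai}f_a\gamma_i=0$ with integer coefficients. Hence
$$
\sum_i\gamma_i^*\eta_i=0,\qquad\text{where }\eta_i=\Big(\sum_ac_{ai}f_a\Big)^*\omega_E,
$$
and the $\eta_i$ are not all zero. Expressing the $\eta_i$ in the basis $(\omega_j)$, we obtain a non-zero linear relation $L_w$ over $K(x)$ between the values $y_{ij}(\xi)$ attached to this zero of $z$. The product $Q=\prod_wL_w$ has degree $\ll d(x)$. (If there is no such $w$, then $\xi$ has bounded height.)

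Discarding finitely many $x$, we may assume that $\xi$ is neither singular nor a branch value of $z$, and that $z^{-1}(\xi)$ consists of points of $V$ at which the $\omega_j$ form a basis. Suppose that $Q$ is the specialization of a functional relation. Then it vanishes on all complex analytic continuations of $y$ to $\xi$. Take a finite index group of loops that lift to closed loops on every sheet of $z$, and whose monodromy has connected Zariski closure. One factor $L_w$ must vanish on a whole orbit of this group. We get $1$-forms $\eta'_i$ on some fiber, not all zero, such that $\sum_i\int_{\gamma\gamma_i}\eta'_i=0$ for all $\gamma$ in a finite index subgroup of $\Gamma$. But by Lemma~\ref{lm:mono}(i) and the Jacobson density theorem, the tuples $(\gamma\gamma_i)_i$ span $H_\Q^{r/e}$. This is a contradiction, so Theorem~\ref{th:BA} gives $h(x)\ll d(x)^C$.

\subsection{Case $rm/e\leq2$}
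Since $e$ divides $r$ and $m$, we now have $r\leq2$ and $k\leq m\leq2$. In particular $k<n$. We will prove that, for $v\in S$ and every conjugate of $x$ in $U_v$,
\begin{equation}\label{eq:local}
\lambda:=-\log|t(x)|_v\ll(\log\Delta(x))^C.
\end{equation}
The divisor $b$ is ample, and the places outside $S$ contribute nothing to the associated height. So \eqref{eq:local} implies $h(x)\ll(\log\Delta(x))^C$. In proving \eqref{eq:local}, we may assume that $\lambda$ is large.

Call an element of $\Z[\mu]$ \emph{small} if its complex absolute values are $\ll(\lambda\Delta(x))^C$. At each place we construct a non-zero power series $u(t)$ that vanishes at $t(x)$, and is a linear combination with small coefficients of finitely many fixed convergent series. The order of $u$ at $0$ is bounded, since $u$ lies in a fixed finite dimensional space. As $u(t(x))=0$, the first non-zero coefficient $a$ of $u$ satisfies
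\begin{equation}\label{eq:upper}
\log|a|_v\leq-\lambda+C\log(\lambda\Delta(x)).
\end{equation}
We then show that
\begin{equation}\label{eq:lower}
\log|a|_v\geq-C\big(\log(\lambda\Delta(x))\big)^C.
\end{equation}
Together, these two inequalities give \eqref{eq:local}.

\subsubsection{Archimedean places}
We need the following consequence of \cite[Th.~2.1]{PW88}.

\begin{Theorem}[Philippon-Waldschmidt]\label{th:PW}
Let $\mathsf G$ be a connected commutative algebraic group over $\ol\Q$, and let $\ub\in\Lie\mathsf G_\C$ satisfy $\exp\ub\in\mathsf G(\ol\Q)$. Let $L$ be a linear form whose coefficients, in a fixed algebraic basis, have bounded degree and multiplicative height at most $B$, with $B\geq3$. If $L(\ub)\neq0$, then $\log|L(\ub)|\geq-C(\log B)^C$.
\end{Theorem}

Trivialize the homology on the slit disc. A class $\delta\in H$ gives a section $\delta(t)$ of $\Lie\Gc$, and
$$
\tilde\delta(t)=\delta(t)-\frac{\log t}{2\pi\imath}(N\delta)(t)
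$$
is holomorphic on the whole disc. We claim that $\tilde\delta\bmod t^j$ is a logarithm of an algebraic point of $\Gc^{(j)}$. If $N\delta=0$, it is a period. In general, use the uniformization $A=\tilde\Gc/Y$ over $K[[t]]$ of \cite[Ch.~III]{FC90}, which is compatible with the analytic one (cf.~\cite{La12}). The point $\exp\tilde\delta$ is the element of $Y$ given by $\delta$, divided by the value at $t$ of the cocharacter $N\delta$. It lies in $\tilde\Gc(\ol\Q[[t]])$, and $\tilde\Gc$ coincides with $\Gc$ modulo $t^j$. This proves the claim. So Theorem~\ref{th:PW} applies to linear forms in the first $j$ Taylor coefficients of the functions $\omega(\tilde\delta)$, where $\delta$ runs over a basis of $H$.

A fixed basis of $H$ and its dual basis have Hodge norms $\ll\lambda^{1/2}$ at $x$ \cite{Sc73}. So the matrix of the endomorphism $T$ of Lemma~\ref{lm:T} has small entries. The space $P=(T-\mu)(H\otimes\Q(\mu))$ has dimension $2(n-k)\geq2$, and $\omega_x$ vanishes on it.

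Suppose that $P\cap\ker N\neq0$. By Cramer's rule, this intersection contains a vector $\delta\neq0$ with small coordinates. Take $u=\omega(\delta)$, which is non-zero by Lemma~\ref{lm:nonzero}.

Otherwise $2(n-k)=r=2$. Choose a basis $\delta_1,\delta_2$ of $P$ with small coordinates, and define $u$ by
$$
2\pi\imath\,u=\omega(\delta_1)\omega(N\delta_2)-\omega(\delta_2)\omega(N\delta_1)=\omega(\tilde\delta_1)\omega(N\delta_2)-\omega(\tilde\delta_2)\omega(N\delta_1).
$$
Here the series $\omega(N\delta_i)/2\pi\imath$ have algebraic coefficients. If $u$ were zero, then $Z$ would lie on a quadric of rank four. Lemma~\ref{lm:Z}(i) excludes this for $n=2$. The only other possibility is $n=3$ and $k=m=e=2$. Then $E$ has no complex multiplication, so $\omega$ is not an eigenform for the imaginary quadratic field $R_\Q$, and Lemma~\ref{lm:Z}(ii) excludes it.

In both cases, Theorem~\ref{th:PW} gives \eqref{eq:lower}.

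\subsubsection{Finite places}
If $k>r$, then $(r,k)=(1,2)$, and no conjugate of $x$ lies in $U_v$ by Proposition~\ref{prop:integral}. So we may assume that $k\leq r$ and $\rk X_v>r$. Fix $\delta_0\in X_v$ outside the span of $X_*(\Tb_b)$.

By (F2), for large $\lambda$ the eigenvalues of the monodromy pairing in a fixed basis are $\gg1$ and $\ll\lambda$. The endomorphism $T$ is self-adjoint for this pairing, with eigenvalues $\ll\Delta(x)$. So its matrix on $X_v$ has small entries.

By (F3), the image of $T-\mu$ has codimension at most $k\leq r$ in $X_v\otimes\Q(\mu)$. It therefore contains a non-zero vector
$$
\delta=c\,\delta_0+\delta_1,\qquad\delta_1\in X_*(\Tb_b)\otimes\Z[\mu],
$$
with small coordinates. The series $u=\rho_\delta$ vanishes at $x$, and is non-zero by Lemma~\ref{lm:nonzero}.

Its first non-zero coefficient is $a=c\theta+\alpha$. Here $\alpha\in K(\mu)$ has logarithmic height $\ll\log(\lambda\Delta(x))$, and $\theta$ is one of finitely many Taylor coefficients of $\rho_{\delta_0}$. Each such $\theta$ is the value of a $K$-linear form at the derivative $d\delta_0\in\Lie\Gc^{(j)}\otimes F$. Now \eqref{eq:lower} follows from Liouville's inequality if $c=0$, and from Lemma~\ref{lm:toric} and Proposition~\ref{prop:measure} if $c\neq0$. This ends the proof of Proposition~\ref{prop:height}.\qed

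\section{Proof of Theorem~\ref{th:special}}\label{sec:count}
By Proposition~\ref{prop:height} and \eqref{eq:MW}, we have
\begin{equation}\label{eq:LGO}
h(x)\ll d(x)^C\quad\text{and}\quad\Delta(x)\ll d(x)^C\qquad(x\in\Sigma).
\end{equation}
By Northcott's theorem, $d(x)$ is unbounded on $\Sigma$. We use the following form of the Pila-Wilkie theorem \cite[Cor.~7.2]{HP16}.

\begin{Theorem}[Habegger-Pila]\label{th:HP}
Let $\mathcal Y_c\subset\R^p\times\R^{p'}$ be the fibers of a family definable in an o-minimal structure, and let $\epsilon>0$. There is a constant $C_\epsilon$, independent of $c$, with the following property. Suppose that the points of $\mathcal Y_c$ whose first component is rational of height at most $B$ have more than $C_\epsilon B^\epsilon$ distinct second components. Then $\mathcal Y_c$ contains a continuous definable path whose first component is semi-algebraic and whose second component is not constant.
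\end{Theorem}

Cover $V(\C)$ by finitely many small discs and sectors at the punctures. On each such set $\mathcal F$, trivialize the homology. The real plane
$$
\Pi(\zeta)=\langle\mathrm{Re}\,\omega_\zeta,\mathrm{Im}\,\omega_\zeta\rangle\subset H^*_\R
$$
is a function of $\zeta\in\mathcal F$ definable in $\R_{\rm an,exp}$. Put $q=4n^2$. For $c\in\R^q$, let
$$
\mathcal Y_c=\Big\{(M_1,\dots,M_q,\zeta)\in\End(H^*_\R)^q\times\mathcal F:\ \Pi(\zeta)\text{ is a full eigenspace of }\sum c_iM_i\Big\}.
$$

Let $x\in\Sigma$, and let $\psi_1,\dots,\psi_q$ be additive generators of $\End(A_x)$ of norm $\ll\Delta(x)$. The plane $\Pi(x)$ is a full eigenspace of some endomorphism $\sum c_i\psi_i$. In case (R) we take $T$. In case (E) we take $f^\vee f$, where $\omega_x$ is pulled back by $f$. We have no bound on the integers $c_i$, but they are the same for all the conjugates of $x$.

At least half of the $d(x)$ complex conjugates of $x$ over $K$ are at distance at least $e^{-Ch(x)}$ from the punctures. At these points, the conjugates of the $\psi_i$ have integer matrices with entries $\ll\Delta(x)h(x)\ll d(x)^C$. For one of the sets $\mathcal F$, we thus get $\gg d(x)$ points of $\mathcal Y_c$ with distinct second components, and with first components of height $\ll d(x)^C$. For $d(x)$ large, Theorem~\ref{th:HP} provides a path in $\mathcal Y_c$.

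Along this path, the planes $\Pi(\zeta)$ are eigenspaces of a semi-algebraic one-parameter family of matrices. On a subarc where $\zeta$ is not constant, they therefore form a point or a real analytic semi-algebraic arc in the Grassmannian. The Zariski closure $Z'$ of the union of the lines $\Pb(\Pi(\zeta)\otimes\C)$ is irreducible, defined over $\R$, and of dimension at most two. It contains $[\omega_\zeta]$ for $\zeta$ in an arc, so it contains $Z$.

By Lemma~\ref{lm:Z}, $Z$ must then be a plane that is not defined over $\R$. But this forces $Z=Z'$, a contradiction.\qed

\section{Proof of Theorem~\ref{th:main}}
We use \cite[Th.~1.5]{EFW18}. In a given stratum, all but finitely many orbit closures have rank one and degree at most two. Moreover, all but finitely many of those of rank one and degree two lie in a fixed finite union of orbit closures of rank two and degree one.

Let $A$ be the admissible subscheme, and let $\Nc_x$ be the orbit closure of $x\in V$. An orbit closure that does not contain $V$ meets it in a finite set. So, with finitely many exceptions, a point $x$ with $\Nc_x\neq\Mc_V$ satisfies $\omega|_{A_x}\neq0$ and one of the following conditions.
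\begin{itemize}
\item[(a)] The locus $\Nc_x$ has rank one and degree one. Then $\Pi(x)$ is rational, so $\omega_x$ is pulled back from an elliptic curve. Its restriction to $A_x$ satisfies (E).
\item[(b)] The locus $\Nc_x$ has rank one and degree two, and lies in an orbit closure $\Nc$ of rank two and degree one that contains $V$. The image of $T\Nc$ in absolute cohomology is a rational sub-variation of rank four containing $\omega$ \cite{Fi16b}. It maps non-trivially to $H^1(A)$, hence onto it, so $\dim A=2$ and this map is an isomorphism. By \cite{Fi16b}, the quadratic field of $\Nc_x$ acts on this factor by real multiplication, with $\omega_x$ as an eigenform. So (R) holds.
\end{itemize}
Theorem~\ref{th:main} now follows from Theorem~\ref{th:special}.\qed

\medskip

Corollary~\ref{cor:SV} follows, because Siegel-Veech constants depend only on the orbit closure \cite{EMM15} and Veech surfaces have closed orbits.

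The family \eqref{eq:example} has Zariski dense symplectic monodromy \cite[Th.~10.1.16]{KS99}, and it degenerates at the roots of $F$. So its Jacobian is admissible. The tangent space of $\Mc_V$ is monodromy invariant, hence equal to $H^1$, and $\Mc_V$ is the whole hyperelliptic component.

\appendix
\section{A transcendence measure for $p$-adic periods}\label{sec:app}
Let $F$ be a finite extension of $K_v$, for a finite place $v$, and write $|\cdot|$ for its absolute value. Call a series $\Theta(z,\xi)=\sum_{i\in\Z}c_i(\xi)z^i$ \emph{Gaussian} if the $c_i$ are analytic over $F$ on a common closed polydisc around $0$, with supremum norms at most $Ce^{-i^2/C}$. Gaussian series form a ring.

Let $\mathsf G$ be a connected commutative algebraic group over $K$. Call $\ub\in\Lie\mathsf G\otimes F$ \emph{toric} if every rational function $\varphi$ regular at the origin satisfies
$$
\varphi\big(\exp(\ub\log z+\xi)\big)=\Theta_1(z,\xi)/\Theta_0(z,\xi)
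$$
near $(z,\xi)=(1,0)$, where $\Theta_0,\Theta_1$ are Gaussian and $\Theta_0(1,0)\neq0$. It suffices to check this on affine coordinates at the origin. The property passes to quotients of $\mathsf G$.

\begin{Lemma}\label{lm:toric}
For $\delta\in X_v$, the vector $d\delta\in\Lie\Gc^{(j)}\otimes F$ is toric.
\end{Lemma}
\begin{proof}
Affine coordinates on $\Gc$ at the origin of $\Gc_b$ are ratios $\vartheta/\vartheta_0$ of sections of an ample line bundle over $\Oc_F[[s]]$, with $\vartheta_0$ non-zero at that point. Their coefficients modulo $s^j$ are affine coordinates on $\Gc^{(j)}$.

On the formal completion, a section $\vartheta$ has a Fourier expansion $\sum_\chi\sigma_\chi$ indexed by the characters of $\Tb_v$. Let $\mathfrak m=(\varpi,s)$. The transformation law of the $\sigma_\chi$ and the positivity of the period pairing \cite[II.5.1]{FC90} show that $\sigma_\chi$ has $\mathfrak m$-adic order at least $|\chi|^2/C-C$. For $\xi$ in a small polydisc of $\Lie\Gc^{(j)}$, we have
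$$
\vartheta\big(\delta(z)\exp\xi\big)=\sum_\chi z^{\langle\chi,\delta\rangle}\sigma_\chi(\exp\xi)\quad\bmod s^j.
$$
So the coefficient of each power of $s$ is Gaussian. Expanding $\vartheta/\vartheta_0$ modulo $s^j$ gives the lemma.
\end{proof}

The transcendence of $p$-adic periods goes back to Bertrand \cite{Be77}. The proof below adapts the periodic case of the method of \cite{PW88}.

\begin{Proposition}\label{prop:measure}
Let $\ub$ be toric, let $\eta$ be a $K$-linear form on $\Lie\mathsf G$, and put $\theta=\eta(\ub)$. For every $\beta\in\ol F\setminus\{\theta\}$ of degree at most two over $K$, with logarithmic height $h(\beta)$, we have
$$
\log|\theta-\beta|\geq-C(1+h(\beta))^C.
$$
\end{Proposition}
\begin{proof}
We may assume that $\eta\neq0$ and, by Northcott's theorem, that $\Lambda=h(\beta)$ is large. Passing to a quotient, we may assume that no algebraic subgroup of $\mathsf G$ of positive dimension has its Lie algebra in $\ker\eta$.

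Let $q=\dim\mathsf G$, $\mathsf G'=\mathsf G\times\Gm$ and $\ub'=(\ub,1)$. Fix a basis $e_1,\dots,e_{q-1}$ of $\ker\eta$ and a vector $e_0$ with $\eta(e_0)=1$, all defined over $K$. Put $e_q=(\beta e_0,1)$. The hyperplane $\mathsf W=\langle e_1,\dots,e_q\rangle$ of $\Lie\mathsf G'$ contains
$$
\ub'-(\theta-\beta)e_0=e_q+\sum_{i=1}^{q-1}a_ie_i,
$$
where the $a_i\in F$ do not depend on $\beta$. Embed $\mathsf G'$ in a projective space, with coordinates $X_i$ such that $X_0\neq0$ at the origin. At the point $\exp(\ub'\log z+\xi)$, with $\xi\in\ker\eta$, these coordinates are given by Gaussian series $\Theta_i(z,\xi)$, and $\Theta_0(1,0)\neq0$.

For a small constant $c_0>0$ to be fixed below, set
$$
y=\lceil\Lambda^2\rceil,\qquad D=\lfloor c_0y^{3q}\rfloor,\qquad L_1=y^2D,\qquad L=y^3D,\qquad U=y^4D.
$$
We assume that $|\theta-\beta|\leq e^{-U}$, and derive a contradiction.

\smallskip\noindent\emph{Step 1: the auxiliary polynomial.}
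For a homogeneous polynomial $P$ of degree $D$ with integer coefficients, write $P(\Theta(z,\xi))=\sum_\tau\phi_\tau(z)\xi^\tau$. For $|\tau|\leq L$, the coefficient of $z^i$ in $\phi_\tau$ has absolute value at most
\begin{equation}\label{eq:gauss}
C^Le^{-i^2/(CD)}.
\end{equation}
We require that, for all $|\tau|\leq L$, the first $L_1$ Taylor coefficients of $\phi_\tau$ at $z=1$ have absolute value at most $e^{-U}$. These are $\ll L_1L^{q-1}\ll D^{q+1}/y$ congruences, each with at most $e^{CU}$ possible residues. There are $\gg D^{q+1}$ monomials of degree $D$ that are linearly independent on $\mathsf G'$. By the pigeonhole principle there is a solution $P$, not identically zero on $\mathsf G'$, of logarithmic height $\ll U/y=L$.

\smallskip\noindent\emph{Step 2: extrapolation.}
Truncate $\phi_\tau$ to the terms with $|i|<L_1/2$. Since $L_1^2/D=U$, the error has Gauss norm at most $e^{-U/C}$ by \eqref{eq:gauss}. After multiplication by a power of $z$, the truncation is a polynomial of degree less than $L_1$, all of whose Taylor coefficients at $1$ have absolute value at most $e^{-U/C}$. So $\phi_\tau$ has Gauss norm at most $e^{-U/C}$.

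Let $\Psi=(P/X_0^D)\circ\exp$. Its Taylor coefficients of order $i$ are bounded by $C^{D+i}$. By the preceding paragraph, its coefficients of order at most $L$ in the directions $e_1,\dots,e_{q-1},\ub'$ are bounded by $C^Le^{-U/C}$. As $|\theta-\beta|\leq e^{-U}$, a bound of the same form holds in the directions $e_1,\dots,e_q$.

The latter coefficients lie in $K(\beta)$. Invariant derivations preserve the coordinate ring of an affine neighborhood of the origin, so these coefficients have height $\ll L(\log L+\Lambda)\ll L\Lambda$. Since $U\geq L\Lambda^2$, Liouville's inequality shows that they are zero. Thus $P$ vanishes at the origin to order greater than $L$ along $\mathsf W$.

\smallskip\noindent\emph{Step 3: the zero estimate.}
By Philippon's theorem \cite[Th.~2.1]{Ph86}, there is a connected algebraic subgroup $\mathsf H\neq\mathsf G'$ such that
$$
L^{\dim\mathsf W-\dim(\mathsf W\cap\Lie\mathsf H)}\deg\mathsf H\leq C_1D^{\,q+1-\dim\mathsf H},
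$$
where $C_1$ depends only on the embedded group $\mathsf G'$. Since $L/D$ is large, we must have $\Lie\mathsf H\subset\mathsf W$. Since $L^q\geq D^{q+1}/c_0$, the choice $c_0<1/C_1$ excludes $\mathsf H=0$.

Now $\mathsf W\cap\Lie\mathsf G=\ker\eta$, so $\mathsf H\cap\mathsf G$ is finite. Hence $\mathsf H$ is a torus of dimension one, and $\deg\mathsf H\ll D$. It is the image of a primitive cocharacter $(\nu,\nu')\in X_*(\mathsf G)\times\Z$, with $\nu'\neq0$, whose coordinates are $\ll\deg\mathsf H$. The inclusion $\Lie\mathsf H\subset\mathsf W$ means that $\beta=\eta(d\nu)/\nu'$. Therefore $\Lambda\ll\log D\ll\log\Lambda$, which is false for large $\Lambda$.
\end{proof}

\begin{thebibliography}{EMM15}
\bibitem[An89]{An89} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects Math. E13, Vieweg, 1989.
\bibitem[BU24]{BU24} G.~Baldi, D.~Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, arXiv:2406.16628.
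\bibitem[Be77]{Be77} D.~Bertrand, \emph{Sous-groupes \`a un param\`etre $p$-adique de vari\'et\'es de groupe}, Invent. Math. 40 (1977).
\bibitem[BP11]{BP11} Yu.~Bilu, P.~Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011).
\bibitem[Bo81]{Bo81} E.~Bombieri, \emph{On $G$-functions}, in Recent progress in analytic number theory, Vol.~2, Academic Press, 1981.
\bibitem[DO21]{DO21} C.~Daw, M.~Orr, \emph{Unlikely intersections with $E\times$CM curves in $\mathcal A_2$}, Ann. Sc. Norm. Super. Pisa 22 (2021).
\bibitem[DO25]{DO25} C.~Daw, M.~Orr, \emph{Zilber-Pink in a product of modular curves assuming multiplicative degeneration}, Duke Math. J. (2025).
\bibitem[De71]{De71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[De74]{De74} P.~Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).
\bibitem[De85]{De85} P.~Deligne, \emph{Le lemme de Gabber}, Ast\'erisque 127 (1985).
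\bibitem[De87]{De87} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.
\bibitem[EFW18]{EFW18} A.~Eskin, S.~Filip, A.~Wright, \emph{The algebraic hull of the Kontsevich-Zorich cocycle}, Ann. of Math. 188 (2018).
\bibitem[EM18]{EM18} A.~Eskin, M.~Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).
\bibitem[EMM15]{EMM15} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).
\bibitem[FC90]{FC90} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[Fi16a]{Fi16a} S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).
\bibitem[Fi16b]{Fi16b} S.~Filip, \emph{Semisimplicity and rigidity of the Kontsevich-Zorich cocycle}, Invent. Math. 205 (2016).
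\bibitem[HP16]{HP16} P.~Habegger, J.~Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem[KS99]{KS99} N.~Katz, P.~Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS, 1999.
\bibitem[KL22]{KL22} B.~Klingler, L.~Lerer, \emph{Abelian differentials and their periods: the bi-algebraic point of view}, preprint, 2022.
\bibitem[La12]{La12} K.-W.~Lan, \emph{Comparison between analytic and algebraic constructions of toroidal compactifications of PEL-type Shimura varieties}, J. Reine Angew. Math. 664 (2012).
\bibitem[MW94]{MW94} D.~Masser, G.~W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. 215 (1994).
\bibitem[MZ12]{MZ12} D.~Masser, U.~Zannier, \emph{Torsion points on families of squares of elliptic curves}, Math. Ann. 352 (2012).
\bibitem[MZ20]{MZ20} D.~Masser, U.~Zannier, \emph{Torsion points, Pell's equation, and integration in elementary terms}, Acta Math. 225 (2020).
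\bibitem[Ng26]{Ng26} D.-M.~Nguyen, \emph{Hilbert surfaces, modular forms, and Siegel-Veech constants}, arXiv:2602.19901.
\bibitem[OAI26]{OAI26} OpenAI, \emph{Elliptic squares and Zilber-Pink for curves in $\mathcal A_2$}, with the companion papers \emph{The $E\times$CM component of Zilber-Pink for curves in $\mathcal A_2$} and \emph{Quaternionic division points on curves in the Siegel threefold}, preprints, github.com/openai/math, 2026.
\bibitem[Ph86]{Ph86} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).
\bibitem[PW88]{PW88} P.~Philippon, M.~Waldschmidt, \emph{Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}, Illinois J. Math. 32 (1988).
\bibitem[PT22]{PT22} J.~Pila, J.~Tsimerman, \emph{Ax-Schanuel and exceptional integrability}, arXiv:2202.04023.
\bibitem[PZ08]{PZ08} J.~Pila, U.~Zannier, \emph{Rational points in periodic analytic sets and the Manin-Mumford conjecture}, Rend. Lincei Mat. Appl. 19 (2008).
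\bibitem[Sc73]{Sc73} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.
\bibitem[Si92]{Si92} A.~Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).
\end{thebibliography}

\end{document}
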